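\documentclass[10pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand\A{\mathbb A}
\newcommand\CC{\mathbb C}
\newcommand\QQ{\mathbb Q}
\newcommand\VV{\mathbb V}
\newcommand\LL{\mathbb L}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\n{\mathfrak n}
\newcommand\GL{\mathsf{GL}}
\newcommand\SL{\mathsf{SL}}
\newcommand\Sp{\mathsf{Sp}}
\newcommand\Or{\mathsf O}
\newcommand\SO{\mathsf{SO}}
\newcommand\rs{\mathrm{rs}}
\newcommand\one{\mathbf 1}
\newcommand\sym[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\renewcommand\Re{\operatorname{Re}}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\orb{orb}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator*\res{res}
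\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Beyond endoscopy for symplectic and even orthogonal groups]{Beyond endoscopy for symplectic and even orthogonal groups: the standard representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Langlands proposed to weight the Arthur--Selberg trace formula by the coefficients of an $L$-function and to recognize, in the limit, the trace formulas of smaller groups. We carry out this program for the standard $L$-functions of $\Sp_{2n}$ and $\Or_{2n}$, in every rank and over every number field, in the setting of a simple trace formula. After Poisson summation, the limit is supported on the image of the Steinberg--Hitchin base of $\Or_{2n}$ or $\Sp_{2n-2}$, respectively. We identify it with the $L$-weighted trace formula of that group, compatibly with all Hecke operators. The cases of smallest rank are the symmetric square, Rankin--Selberg and Asai $L$-functions of $\GL_2$. For anisotropic orthogonal groups the limit formula needs no cuspidality assumption, and the nontempered terms are isolated by the rank of the dual variable.
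\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
Let $G$ be a reductive group over a number field $F$ and let $r$ be a representation of its $L$-group. Fix a finite set $S$ of places and a test function $f_S$ on $G(F_S)$. For each ideal $\n$ prime to $S$ there is a spherical function $b^\n$ whose trace on $\pi$ is the Dirichlet coefficient $a_\pi(\n)$ of $L^S(s,\pi,r)$. Put $f^\n=f_S\otimes b^\n$.

Langlands' \emph{Beyond Endoscopy} \cite{Lan}, in the form suggested by Sarnak \cite{Sar}, averages the trace formula for $f^\n$ over $N\n\leq Y$. Once the nontempered spectrum has been removed, the average should tend to
\begin{equation}\label{eq:goal}
\sum_\pi m_\pi\Tr\pi_S(f_S)\res_{s=1}L^S(s,\pi,r).
\end{equation}
Only representations coming from smaller groups are expected to survive. There are three tasks. The first is to locate the nontempered spectrum on the geometric side. The second is to compute the limit from the geometric side, which gives what Arthur \cite{Art} calls the \emph{$r$-trace formula}. The third is to compare the result with trace formulas for the smaller groups.

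For $\GL_2$ over $\QQ$, Altu\u{g} \cite{Alt1} accomplished the first task by Poisson summation, following \cite{FLN}. Cheng \cite{Ch1} allowed ramification, and his paper is our starting point. See \cite{EELKW} for number fields and \cite{DE} for $\GL_3$. The limit has been studied for the standard representation of $\GL_2$ \cite{Alt3,Ch3,Ch5}, where \eqref{eq:goal} vanishes, and for the symmetric square with a simple trace formula \cite{ChS}, where the smaller groups are tori. Related work includes \cite{DW,War,Won}. The Kuznetsov formula has been used for the symmetric square \cite{Ven} and for the Rankin--Selberg and Asai $L$-functions of $\GL_2$ \cite{He1,He2}. To our knowledge, the comparison has not been made with the Arthur--Selberg trace formula for a nonabelian smaller group, or for a family of groups of unbounded rank.

\subsection{The main result in this paper and proof strategy}
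Let $V$ be a nondegenerate symplectic or quadratic space of dimension $2n$ over $F$. Let $G$ be its isometry group and $\g$ the Lie algebra of $G$. Let $r$ be the standard representation, of dimension $2n+1$ or $2n$. Let $\chi$ be a Hecke character with $\chi^2=1$, taken to be trivial when $V$ is quadratic. From now on $a_\pi(\n)$, $b^\n$ and $f^\n$ refer to $L^S(s,\pi\times\chi)=L^S(s,\pi,r\otimes\chi)$. Put
\[
(\kappa,e)=(n,1)\ \text{ if $V$ is symplectic},\qquad (\kappa,e)=(n-1,2)\ \text{ if $V$ is quadratic}.
\]

The Cayley transform $c(X)=(1+X)(1-X)^{-1}$ identifies $\{X\in\g\mid\det(1-X)\neq0\}$ with $G^\flat=\{\gamma\in G\mid\det(1+\gamma)\ne0\}$. For a Schwartz function $\phi$ on $\g(F_S)$, define $f_{\phi,s}$ to be zero outside $G^\flat(F_S)$, and
\begin{equation}\label{eq:fphi}
f_{\phi,s}(c(X))=\chi(\det(1-X))\,|\det(1-X)|^{s+\kappa}\phi(X).
\end{equation}
Every $f_S\in C_c^\infty(G^\flat(F_S))$ equals $f_{\phi_s,s}$ for a unique $\phi_s\in C_c^\infty(\g(F_S))$. Let $b_s=\sum_\n b^\n N\n^{-s}$. For $h$ in the spherical Hecke algebra $\cH^S$ and $\Re s$ large, we study
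\[
D_G(s,\phi,h)=I\big(f_{\phi,s}\otimes(h*b_s)\big),\qquad I(f)=\int_{G(F)\backslash G(\A)}\sum_{\gamma\in G(F)}f(g^{-1}\gamma g)\,dg.
\]

We call $\phi$ \emph{simple} if it satisfies a cuspidality condition at one finite place (Definition \ref{def:simple}). Its other components are arbitrary.

For semisimple $T\in\g(F)$, invertible in the symplectic case, define
\[
\Lambda^S(s,T)=\begin{cases}
L^S(s,\chi\chi_T),&\text{if $V$ is symplectic},\\[2pt]
\prod_{i=1}^{j}\zeta_F^S(2s-2i+1),&\text{if $V$ is quadratic and $\dim\ker T=2j$}.
\end{cases}
\]
Here $\chi_T$ is the quadratic character attached to $(-1)^n\det T$. In Section \ref{sec:zagier} we define explicit Dirichlet polynomials $P_s^h$ on $\g(\A^S)$.

\begin{theorem}[Poisson summation]\label{thm:poisson}
Suppose that $\phi$ is simple or that $V$ is anisotropic. For $\Re s$ large,
\begin{equation}\label{eq:poisson}
D_G(s,\phi,h)=\sum_T\vol(T)\,\Lambda^S(s,T)\,\orb(\widehat\phi\otimes P^h_s;T),
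\end{equation}
where $T$ runs over the $G(F)$-classes in $\g(F)$, and only over the regular elliptic ones if $\phi$ is simple. The right side converges absolutely for every $s\in\CC$ away from the poles of the $\Lambda^S(s,T)$. It continues $D_G$ meromorphically, with polynomial growth in vertical strips.
\end{theorem}

Call a regular elliptic $T$ \emph{polar} if $\Lambda^S(s,T)$ has a pole. This means that $\chi_T=\chi$ in the symplectic case and that $\det T=0$ in the orthogonal case. Equivalently, the invariants of $T$ come from a rational point of the Steinberg--Hitchin base of $\mathfrak{so}_{2n}$ with discriminant $\chi$, or of $\mathfrak{sp}_{2n-2}$. Let $c_S=\res_{s=1}\zeta^S_F(s)$.

\begin{theorem}[The $r$-trace formula]\label{thm:limit}
Let $f_S\in C_c^\infty(G^\flat(F_S))$ and let $w\in C_c^\infty(0,\infty)$ have Mellin transform $\widetilde w$. Let $C>0$ and $Y\geq1$.
\begin{enumerate}
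\item If $f_S$ is simple, then
\[
\sum_\n I(f^\n)\,w\!\left(\frac{N\n}{Y}\right)=\widetilde w(1)\,Y\cdot\frac{c_S}{e}\sum_{T\ \mathrm{polar}}\vol(T)\orb(\widehat{\phi_1}\otimes\cN^S;T)+O(Y^{-C}),
\]
where $\cN^S$ is the lattice counting function of Section \ref{sec:isolation}.
\item If $V$ is anisotropic, the same sum is $\sum_{j=1}^n\widetilde w(j)A_j(f_S)Y^j+O(Y^{-C})$. The coefficient $A_j(f_S)$ is given by \eqref{eq:Aj} and involves only those $T$ with $\dim\ker T\geq2j$.
\end{enumerate}
\end{theorem}

The leading term in (2) has the size of the contribution of the trivial representation. It comes from $T=0$ alone, as in \cite{Alt1,Ch1}.

We now introduce the smaller groups. They are the isometry groups $H$ of the following spaces $W$, each taken with a character $\chi_H$.
\begin{itemize}
\item If $V$ is symplectic, $W$ runs over the finitely many classes of quadratic spaces of dimension $2n$ and discriminant character $\chi$ that have self-dual lattices outside $S$. We take $\chi_H=1$.
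\item If $V$ is quadratic, we assume $n\geq2$. Then $W$ is symplectic of dimension $2n-2$, and $\chi_H$ is the discriminant character $\chi_V$.
\end{itemize}
The rule
\begin{equation}\label{eq:satake}
r(t_G)\otimes\chi=\big(r(t_H)\otimes\chi_H\big)\oplus1
\end{equation}
sends Satake parameters of $H$ to those of $G$. It defines a homomorphism $h\mapsto h^H$ of Hecke algebras.

\begin{theorem}[Comparison]\label{thm:compare}
Let $\phi$ be simple and let $(\phi^H)$ be a matching family, with measures as in Section \ref{subsec:global}. Then each $D_H(s,\phi^H,h^H)$ is entire, and for every $h\in\cH^S$,
\[
\res_{s=1}D_G(s,\phi,h)=\frac{c_S}{e}\sum_W D_H(1,\phi^H,h^H).
\]
\end{theorem}

Matching is defined in Definition \ref{def:match}, and matching families are constructed in Appendix \ref{app}. The theorem is the geometric form of the identity $L(s,\pi\times\chi)=\zeta_F(s)L(s,\sigma\times\chi_H)$ for a lift $\pi$ of $\sigma$. For $G=\Sp_2$ the representation $r$ is the symmetric square. For $G=\Or_4$ it is the Rankin--Selberg or the Asai representation, $H$ is $\SL_2$, and the common value of the two sides is a sum over $2\times2\times2$ cubes, twisted in the Asai case.

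These results do not give a new case of functoriality or a new bound towards the Ramanujan conjecture. The lifts that occur are theta lifts, and their relation to poles of $L$-functions is known \cite{KR,Moe}. For isotropic groups we also leave the continuous spectrum untreated. Our contribution is the geometric side of the $r$-trace formula and its comparison with the smaller groups.

The local ingredients come from the doubling method \cite{GPSR}, the theory of Siegel series \cite{Kit,Shi} and the unramified theta correspondence \cite{Ral}. The Cayley transform plays a similar local role in \cite{JLZ}, and dual pairs were used to compare relative trace formulas in \cite{MR,GW}. One can view Theorem \ref{thm:poisson} as a traced Fourier expansion of a Siegel Eisenstein series, and Theorem \ref{thm:compare} as a traced Rallis inner product formula. The proofs of the three theorems use neither the continuation of Eisenstein series nor a regularized Siegel--Weil formula.

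The argument has four steps.
\begin{itemize}
\item \textbf{Passage to the Lie algebra.} We sum over $\n$ first. The Cayley transform and the product formula then turn the kernel into a sum over $\g(F)$.
\item \textbf{Poisson summation.} We sum over the whole Lie algebra, before taking orbital integrals. No approximate functional equation is needed. The Fourier transform is a higher rank version of the Zagier $L$-function.
\item \textbf{Isolation of the polar terms.} We shift a contour. The residue of the Zagier-type $L$-function counts self-dual lattices.
\item \textbf{Computation of the polar term.} We rewrite the count as a sum over $\Hom(V,W)$ and unfold it along the other moment map.
\end{itemize}
The following table relates these steps to the case of $\GL_2$.

\begin{center}
\begin{tabular}{|l|l|}
\hline
\textbf{$\GL_2$, as in \cite{Alt1,Ch1}}&\textbf{This paper}\\\hline
Sum over the trace&Sum over $\g(F)$, Proposition \ref{prop:kernel}\\\hline
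Kloosterman-type series at zero frequency&All frequencies, Propositions \ref{prop:fourier} and \ref{prop:euler}\\\hline
$1$-dimensional term&Degenerate frequencies, \eqref{eq:Aj}\\\hline
Remaining frequencies&Trace formula of $H$, Theorem \ref{thm:compare}\\\hline
\end{tabular}
\end{center}

\subsection{Notations}
\begin{itemize}
\item $\psi$ is a nontrivial character of $F\backslash\A$, and $[G]=G(F)\backslash G(\A)$.
\item $S$ contains the places above $2$ and $\infty$ and those where $\psi$ or $\chi$ ramifies. We fix a lattice in $V$ whose completions $L_v$ are self-dual for $v\notin S$, and similarly in $W$. Their stabilizers have volume $1$.
\item The form on $V$ is $(\,,)$, and $A^\#$ is the dual of a lattice $A$. For $T\in\g$ put $B_T(v,v')=(Tv,v')$. This form is symmetric if $V$ is symplectic and alternating if $V$ is quadratic.
\item The discriminant character of a quadratic space of dimension $2m$ is the one attached to $(-1)^m\det$.
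\item $\langle X,T\rangle=\frac12\Tr(XT)$ and $\widehat\phi(T)=\int\phi(X)\psi(\langle X,T\rangle)\,dX$, with self-dual measures.
\item $\g^\rs$ is the set of regular semisimple elements. Over a local field such an element is \emph{elliptic} if its centralizer is compact.
\item $\vol(T)$ is the volume of $[G_T]$, and $\orb(\Psi;T)=\int_{G_T(\A)\backslash G(\A)}\Psi(\Ad(g)^{-1}T)\,dg$.
\item At a place $v\notin S$ we drop $v$ and write $\cO$, $\varpi$, $q$ for the integers, a uniformizer and the size of the residue field. The length of an $\cO$-module is denoted by $\ell$.
\end{itemize}

\section{Elementary computations}
\subsection{The trace formula}
\begin{definition}\label{def:simple}
Fix a finite place $v_0\in S$. A function $\phi=\phi_{v_0}\otimes\phi'$ is \emph{simple} if
\begin{enumerate}
\item $\widehat\phi_{v_0}$ is supported on regular elliptic elements;
\item $\det(1-X)$ is the square of a unit on the support of $\phi_{v_0}$;
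\item $f_{v_0}=\phi_{v_0}\circ c^{-1}$ satisfies $\int_Uf_{v_0}(\gamma u)\,du=0$ for all $\gamma$ and all unipotent radicals $U$ of proper parabolic subgroups.
\end{enumerate}
A function $f_S\in C_c^\infty(G^\flat(F_S))$ is simple if $\phi_s$ is. By (2) this does not depend on $s$.
\end{definition}

Every sufficiently dilated function on the regular elliptic set is the Fourier transform of such a $\phi_{v_0}$ (Lemma \ref{lem:simple}).

\begin{lemma}\label{lem:trace}
Let $f_S\in C_c^\infty(G^\flat(F_S))$. Suppose that $f_S$ is simple or that $V$ is anisotropic. Then
\[
I(f^\n)=\sum_\pi m_\pi a_\pi(\n)\Tr\pi_S(f_S),
\]
summed over cuspidal $\pi$ unramified outside $S$. For $\Re s$ large, $D_G(s,\phi_s,1)=\sum_\n I(f^\n)N\n^{-s}$.
\end{lemma}
\begin{proof}
In both cases $R(f^\n)$ has image in the cuspidal spectrum. It is therefore of trace class, with trace $I(f^\n)$. Its trace norm is at most $\|b^\n\|_{L^1}$ times that of $R(f_S\otimes1)$, so it grows polynomially in $N\n$. The trace norm bounds the $L^1$-norm of the kernel on the diagonal. Hence we may sum over $\n$ under the integral.
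\end{proof}

\subsection{Local computation}
Let $v\notin S$. Put $z=\chi(\varpi)q^{-s}$, $u=q^{-\kappa}z$ and
\[
\Delta(u)=\begin{cases}(1-u)\prod_{i=1}^n(1-q^{2i}u^2),&\text{if $V$ is symplectic},\\[2pt] \prod_{i=0}^{n-1}(1-q^{2i}u^2),&\text{if $V$ is quadratic}.\end{cases}
\]
The unramified computation of the doubling method is the following formula.

\begin{theorem}[Piatetski-Shapiro and Rallis \cite{GPSR}; see also \cite{LR}]\label{thm:basic}
The spherical function with Satake transform $L(s,\pi\times\chi)$ is
\[
b_s(\gamma)=\Delta(u)^{-1}u^{\ell(L/(L\cap\gamma^{-1}L))}.
\]
\end{theorem}

For a lattice $A\subseteq L$ and $X\in\g$, put
\[
A_X=\{w\in A^\#\mid Xw\in A\},\qquad \nu_A(X)=\ell(A^\#/A_X),\qquad\lambda(A)=\ell(L/A).
\]

Let $L'=gL$ with $g\in G$, and let $A=L\cap L'$, so that $A^\#=L+L'$. By the Cartan decomposition there are hyperbolic pairs $e_i,f_i$ and integers $\lambda_i>0$ with
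\[
L=L_0\perp\bigoplus_i(\cO e_i+\cO f_i),\qquad L'=L_0\perp\bigoplus_i(\varpi^{\lambda_i}\cO e_i+\varpi^{-\lambda_i}\cO f_i).
\]
Let $X_{L'}\in\g$ act by $-1$ on the $e_i$, by $1$ on the $f_i$ and by $0$ on $L_0$. It preserves $L$ and $L'$, and
\begin{equation}\label{eq:X0}
(1-X_{L'})A^\#\subseteq L,\qquad(1+X_{L'})A^\#\subseteq L'.
\end{equation}
For a spherical function $h$, write $h(gL)=h(g)$ and define
\[
\varphi^h_s(X)=\Delta(u)^{-1}\sum_{L'}h(L')\,u^{\nu_A(X-X_{L'})-\lambda(A)},\qquad A=L\cap L'.
\]

\begin{proposition}\label{prop:cayley}
If $\det(1-X)\neq0$, then
\[
(h*b_s)(c(X))=\chi(\det(1-X))\,|\det(1-X)|^{s+\kappa}\varphi_s^h(X).
\]
\end{proposition}
\begin{proof}
By Theorem \ref{thm:basic},
\[
(h*b_s)(\gamma)=\Delta(u)^{-1}\sum_{L'}h(L')u^{\ell(L/(L\cap\gamma^{-1}L'))}.
\]
For $\gamma=c(X)$, the lattice $L\cap\gamma^{-1}L'$ is the image under $1-X$ of
\[
\{w\mid(1-X)w\in L,\ (1+X)w\in L'\}.
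\]
Since $2$ is a unit, every such $w$ lies in $A^\#$. By \eqref{eq:X0}, the two conditions on $w\in A^\#$ are together equivalent to $(X-X_{L'})w\in A$. The exponent of $u$ is thus $\nu_A(X-X_{L'})-\lambda(A)+\ord\det(1-X)$.
\end{proof}

\subsection{Global computation}
For $h=\bigotimes h_v\in\cH^S$ put $\varphi_s^h=\bigotimes_{v\notin S}\varphi_s^{h_v}$, and extend by linearity.

\begin{proposition}\label{prop:kernel}
Suppose that $\phi$ is simple or that $V$ is anisotropic. For $g\in G(\A)$ and $\Re s$ large,
\[
\sum_{\gamma\in G(F)}\big(f_{\phi,s}\otimes(h*b_s)\big)(g^{-1}\gamma g)=\sum_{X\in\g(F)}(\phi\otimes\varphi_s^h)(\Ad(g)^{-1}X).
\]
\end{proposition}
\begin{proof}
Only elements $\gamma=c(X)$ contribute on the left. The factors involving $\det(1-X)\in F^\times$ in \eqref{eq:fphi} and Proposition \ref{prop:cayley} have product $1$. It remains to consider $X\in\g(F)$ with $\det(1-X)=0$. If $\phi$ is simple, these contribute nothing by Definition \ref{def:simple} (2). If $V$ is anisotropic there are none, because a vector fixed by $X$ is isotropic. Absolute convergence is checked in Section \ref{sec:poisson}.
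\end{proof}

\section{A Zagier-type $L$-function}\label{sec:zagier}
In this section we compute the Fourier transform of $\varphi^h_s$ and its value at $s=1$. We work at a place $v\notin S$. The overlattice method is classical; see \cite{Kit}.

Let $A$ be a lattice of rank $2n$ with a symmetric or alternating form $B$, possibly degenerate. The quantities $\kappa$, $u$ and $\Delta(u)$ are those of the symplectic group if $B$ is symmetric, and those of the orthogonal group if $B$ is alternating.

For a lattice $M$ on which $B$ is integral, let $d=d(M)$ be the dimension of the radical of $M/\varpi M$. If $B$ is symmetric and $d$ is even, let $\epsilon_M$ be $1$ or $-1$ according as the nondegenerate quotient of $M/\varpi M$ is split or not. In all other cases put $\epsilon_M=0$.

\begin{definition}
We put
\[
\cL(z;A,B)=\sum_{M\supseteq A}(qz^2)^{\ell(M/A)}\beta(M,z),\qquad\beta(M,z)=\frac{\prod_{i=1}^{\lfloor d/2\rfloor}(1-q^{2i}z^2)}{1-\epsilon_Mq^{d/2}z},
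\]
where $M$ runs over the lattices containing $A$ on which $B$ is integral.
\end{definition}

Since $(qz^2)^{\ell(M/A)}=[M:A]^{1-2s}$, this has the shape of a local factor of the Zagier $L$-function in \cite{Alt1,Ch1}. The sum is finite if $B$ is nondegenerate, and $\beta(M,z)$ is a polynomial if $d>0$.

\begin{lemma}\label{lem:density}
Let $E$ be a self-dual lattice of rank $2k$ with the same symmetry as $B$. Assume $k\geq n$, and $k>n$ in the symmetric case. Let $u=\epsilon_Eq^{-k}$ in the symmetric case and $u=q^{-k}$ otherwise, and let $z=q^\kappa u$. Under pullback of the form, the Haar probability measure on $\Hom(A,E)$ has image
\[
\Delta(u)\cL(z;A,B)\,dB,
\]
where $dB$ gives volume $1$ to the forms integral on $A$.
\end{lemma}
\begin{proof}
Almost every $x\in\Hom(A,E)$ is injective. We sort these maps by $M=x^{-1}(E)$. The maps belonging to $M$ are the elements of $\Hom(M,E)$ that are injective modulo $\varpi$. The lattice $\Hom(M,E)$ has volume $q^{-2k\ell(M/A)}$, and the forms integral on $M$ have volume $q^{-(2\kappa+1)\ell(M/A)}$. The quotient of these volumes is $(qz^2)^{\ell(M/A)}$.

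The pullback map is smooth at every $x$ that is injective modulo $\varpi$. By Hensel's lemma, it remains to count the injective isometries $M/\varpi M\to E/\varpi E$ and to divide by $q$ raised to the dimension of the fibre. We claim that the result is $\Delta(u)\beta(M,z)$.

First embed a complement to the radical. By Witt's theorem the number of ways is a quotient of orders of finite classical groups. Then choose the images of a basis of the radical, one isotropic vector at a time. The two normalized counts are as follows.
\begin{itemize}
\item For $B$ alternating and a complement of dimension $2a$, they are
\[
\prod_{i=0}^{a-1}(1-q^{2i}u^2)\qquad\text{and}\qquad\prod_{i=a}^{a+d-1}(1-q^{2i}u^2).
\]
\item For $B$ symmetric and a complement of dimension $2a+1$, they are
\[
(1-u)\prod_{i=1}^{a}(1-q^{2i}u^2)\qquad\text{and}\qquad\prod_{i=a+1}^{a+d}(1-q^{2i}u^2).
\]
\item For $B$ symmetric and a complement of dimension $2a$, put $u'=\epsilon_Mq^au$. They are
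\[
\frac{1-u}{1-u'}\prod_{i=1}^a(1-q^{2i}u^2)\qquad\text{and}\qquad\prod_{i=0}^{d-1}(1-q^iu')(1+q^{i+1}u').
\]
\end{itemize}
In each case the product is $\Delta(u)\beta(M,z)$.
\end{proof}

\begin{proposition}\label{prop:fourier}
Let $A\subseteq L$ and let $|z|$ be small. The Fourier transform of $\Delta(u)^{-1}u^{\nu_A(X)-\lambda(A)}$ is
\begin{equation}\label{eq:ftA}
(q^{\kappa+1}z)^{-\lambda(A)}\cL(z;A,B_T).
\end{equation}
Consequently
\begin{equation}\label{eq:ft}
\widehat{\varphi^h_s}(T)=\sum_{L'}h(L')\,\psi(\langle X_{L'},T\rangle)\,(q^{\kappa+1}z)^{-\lambda(A)}\cL(z;A,B_T),\qquad A=L\cap L'.
\end{equation}
\end{proposition}
\begin{proof}
Take $E$ split of rank $2k$. An element $x\in\Hom(A,E)$ is a tuple $(x_i,y_i)_{i\leq k}$ of vectors in $A^\#$. If its pullback form is $B_T$, then $\langle X,T\rangle=\pm\sum_i(Xx_i,y_i)$. Averaging first over the $y_i$, we see that the mean of $\psi(-\langle X,T\rangle)$ is $q^{-k\nu_A(X)}$.

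For large $k$ this function of $X$ is integrable. Its Fourier transform is then the density in Lemma \ref{lem:density}, taken with respect to the self-dual measure. That measure gives volume $q^{(2\kappa+1)\lambda(A)}$ to the forms integral on $A$. This proves \eqref{eq:ftA} for $u=q^{-k}$ and almost all $T$.

The number of $M$ with $\ell(M/A)=j$ is $q^{O(j)}$, so both sides are continuous in $T$ for large $k$. They therefore agree for every $T$. Both sides are meromorphic in $u$ near $0$, and they agree on a sequence tending to $0$. This proves \eqref{eq:ftA}, and \eqref{eq:ft} follows by translation.
\end{proof}

\begin{proposition}\label{prop:euler}
\begin{enumerate}
\item If $B$ is symmetric and nondegenerate, with discriminant character $\chi_B$, then $\cL(z;A,B)/L(s,\chi\chi_B)$ is a polynomial in $z$. It equals $1$ if $A$ is self-dual for $B$.
\item If $B$ is alternating with radical of dimension $2j$, and $A_1$ is the image of $A$ modulo the radical, then
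\[
\cL(z;A,B)=\cL(q^jz;A_1,B)\prod_{i=1}^j(1-q^{2i-1}z^2)^{-1}.
\]
The first factor is a polynomial. It equals $1$ if $A_1$ is self-dual for $B$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Only self-dual $M$ have a denominator. If one exists, then $\chi_B$ is unramified and $\epsilon_M=\chi_B(\varpi)$.

(2) Let $K$ be the radical and write $A=A_0\oplus A_1$ with $A_0=A\cap K$. A lattice $M\supseteq A$ is given by $M_0=M\cap K$, its image $M_1\supseteq A_1$, and a homomorphism $M_1/A_1\to K/M_0$. There are $q^{2j\ell(M_1/A_1)}$ such homomorphisms, and $d(M)=d(M_1)+2j$. The sum over $M_0$ is $\prod_{i=1}^{2j}(1-q^iz^2)^{-1}$. Its factors with even $i$ cancel the first $j$ factors of $\beta(M,z)$, and what remains of $\beta(M,z)$ is $\beta(M_1,q^jz)$.
\end{proof}

Let $\Lambda_v(s,T)$ be the Euler factor of $\Lambda^S(s,T)$. We can now define
\[
P^{h_v}_s(T)=\widehat{\varphi_s^{h_v}}(T)/\Lambda_v(s,T),\qquad P_s^h=\prod_{v\notin S}P_s^{h_v}.
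\]
Each factor is a Laurent polynomial in $q^{-s}$.

Let $\cN(A,B)$ be the number of $B$-self-dual lattices in the quotient by the radical that contain the image of $A$.

\begin{proposition}\label{prop:value}
Let $s=1$. Suppose that $B$ is symmetric and nondegenerate with $\chi_B=\chi$, or that $B$ is alternating with radical of dimension $2$. Then
\[
(1-q^{-1})\,\cL(z;A,B)=\cN(A,B).
\]
\end{proposition}
\begin{proof}
\emph{Case 1: $B$ is symmetric.} Put $\epsilon=\chi(\varpi)$, so that $z=\epsilon/q$. If $M$ is self-dual, then $(1-q^{-1})\beta(M,z)=1$. Otherwise $\beta(M,z)$ is $1$, $1+\epsilon\epsilon_M$ or $0$ according as $d=1$, $d=2$ or $d\geq3$. We claim that this is the number of self-dual $N\supset M$ with $N/M$ cyclic.

Splitting off a self-dual summand, we may assume that $M$ has rank $d$ and that $B$ is divisible by $\varpi$ on $M$. If $N/M$ is cyclic, the image of $M$ in $N/\varpi N$ is a totally isotropic hyperplane. Hence $d\leq2$. For $d=1$ there is exactly one $N$, because $\chi_B$ is unramified. For $d=2$ and $\epsilon\epsilon_M=-1$, the plane $N/\varpi N$ would be anisotropic, so there is none.

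For $d=2$ and $\epsilon\epsilon_M=1$ the plane is hyperbolic. Its self-dual lattices are $N_i=\varpi^i\cO\oplus\varpi^{-i}\cO$. Let $\varpi^a\cO$ and $\varpi^b\cO$ be the two projections of $M$. Some vector of $M$ generates both, so $a+b\geq1$. We have $M\subseteq N_i$ for $-b\leq i\leq a$, and the quotient is cyclic exactly for $i=a$ and $i=-b$. This proves the claim.

It follows that
\[
(1-q^{-1})\cL(z;A,B)=\sum_{N}\frac1{[N:A]}\Bigg(1+\sum_{\substack{A\subseteq M\subsetneq N\\ N/M\text{ cyclic}}}(1-q^{-1})[N:M]\Bigg),
\]
where $N\supseteq A$ is self-dual. The bracket counts the elements of the dual module of $N/A$ according to the submodule they generate. It therefore equals $[N:A]$.

\emph{Case 2: $B$ is alternating.} By Proposition \ref{prop:euler} (2) we must show that $\cL(1;A,B)=\cN(A,B)$ for nondegenerate $B$ of any even rank. We may assume that $A$ lies in a $B$-self-dual lattice $L$, since otherwise both sides vanish. Put $\lambda=\ell(L/A)$.

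The function $u^{\nu_L}$ is the restriction to the big cell of the spherical vector in a Siegel degenerate principal series $I(z)$ of a split special orthogonal group. Its translates by the Levi subgroup include the functions $u^{\nu_A-\lambda}$. By Karel's theorem \cite{Kar} (see also \cite{LR}), the functionals on $I(z)$ that transform under the unipotent radical by a given nondegenerate character form a line. For generic $z$ we have $I(z)\cong I(1/(qz))$. Hence the function \eqref{eq:ftA} of $A$, which equals $1$ at $A=L$, is unchanged by $z\mapsto1/(qz)$. In particular
\[
\cL(1;A,B)=q^{\lambda}\cL(q^{-1};A,B).
\]
At $z=q^{-1}$ only self-dual $M$ contribute, each with weight $q^{-\lambda}$.
\end{proof}

\section{Poisson summation}\label{sec:poisson}
We prove Theorem \ref{thm:poisson} after two estimates. Let $\g(F)'$ be the set of semisimple $T\in\g(F)$ that lie in no proper rational parabolic subalgebra and that are invertible if $V$ is symplectic. Every $T$ that can contribute to \eqref{eq:poisson} lies in this set. Write $T_g=\Ad(g)^{-1}T$, and let $\|T_g\|$ be a norm of its archimedean component. We may assume that $V$ is not a hyperbolic quadratic plane, which has no nonzero simple functions. Then $[G]$ has finite volume.

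\begin{lemma}\label{lem:reduction}
Let $\Omega\subset\g(\A_{\mathrm{fin}})$ be compact. For $R\geq1$, the number of $T\in\g(F)'$ with $T_{g,\mathrm{fin}}\in\Omega$ and $\|T_g\|\leq R$ is $O(R^C)$ for some $C$, uniformly in $g\in G(\A)$.
\end{lemma}
\begin{proof}
By reduction theory we may take $g=ak$. Here $k$ lies in a fixed compact set, and $a$ is an archimedean point of a maximal split torus with $\alpha(a)\gg1$ for all simple roots $\alpha$. Then $T$ lies in a fixed lattice and $\|\Ad(a)^{-1}T\|\ll R$.

Since $T$ is not in the maximal parabolic subalgebra attached to $\alpha$, it has a nonzero component in $\g_{-\beta}$ for some positive root $\beta\geq\alpha$. Hence $\alpha(a)\ll\beta(a)\ll R$. So $\|T\|$ is bounded by a power of $R$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:growth}
Fix $h$, a vertical strip and a compact set $\Omega$ as above. There is a constant $C$ such that, for $T\in\g(F)'$ with $T_{g,\mathrm{fin}}\in\Omega$,
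\[
(s-1)\cdots(s-n)\,\Lambda^S(s,T)\,P_s^h(T_g)\ll(1+|s|)^C(1+\|T_g\|)^C.
\]
\end{lemma}
\begin{proof}
Let $m$ be the rank of $T$ and let $a(T)$ be the sum of its principal $m\times m$ minors. This invariant is nonzero because $T$ is semisimple. By the product formula, the norm of the numerator of $a(T)$ is bounded by a power of $1+\|T_g\|$.

Let $v\notin S$ with $h_v=1$, and suppose that $T_{g,v}$ is integral, as otherwise $P_s^{h_v}$ vanishes. Put $e_v=\ord_va(T)$. The determinant of $B_{T_g}$ on $L_v$ modulo its radical generates the ideal of $m\times m$ minors, so its valuation is at most $e_v$. If $e_v=0$, then $P^{h_v}_s(T_g)=1$ by Proposition \ref{prop:euler}. Otherwise it is a sum of at most $q^{2ne_v}$ terms, each of size $q^{O(e_v)}$. At the finitely many places with $h_v\neq1$ the same bound holds up to a constant. This bounds $P_s^h(T_g)$.

The conductor of $\chi\chi_T$ is also bounded by a power of $1+\|T_g\|$. The convexity bound for Hecke $L$-functions completes the proof.
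\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
The number of $X$ modulo $\g(\cO)$ with $\nu_L(X)=j$ is at most $q^{j\dim\g}$. Hence $\varphi_s^h$ is integrable on $\g(\A^S)$ for $\Re s$ large. It is also invariant under a compact open subgroup, so its Fourier transform is bounded and compactly supported.

It follows that the sum of $(\phi\otimes\varphi_s^h)\circ\Ad(g)^{-1}$ over cosets of $\g(F)$ converges absolutely to a continuous function with summable Fourier coefficients. By Proposition \ref{prop:kernel} and Poisson summation,
\begin{equation}\label{eq:dualkernel}
\sum_{\gamma\in G(F)}\big(f_{\phi,s}\otimes(h*b_s)\big)(g^{-1}\gamma g)=\sum_{T\in\g(F)'}\Lambda^S(s,T)\,(\widehat\phi\otimes P_s^h)(T_g).
\end{equation}
If $\phi$ is simple, only regular elliptic $T$ occur here. If $V$ is anisotropic, then $\g(F)'=\g(F)$.

The function $\widehat\phi$ is Schwartz. By Lemmas \ref{lem:reduction} and \ref{lem:growth}, the right side of \eqref{eq:dualkernel} times $(s-1)\cdots(s-n)$ converges absolutely for all $s$. In a vertical strip it is $O((1+|s|)^C)$ uniformly in $g$. For a fixed support of $\widehat\phi$ at the finite places, the implied constant is bounded by a Schwartz seminorm of $\phi$. We integrate over $[G]$ and collect conjugacy classes to obtain the theorem.
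\end{proof}

\section{Isolation of the polar terms}\label{sec:isolation}
Put $\cN^S(T)=\prod_{v\notin S}\cN(L_v,B_T)$.

\begin{theorem}\label{thm:residue}
Let $\phi$ be simple. Then $D_G(s,\phi,h)$ is holomorphic except for at most a simple pole at $s=1$, and
\begin{equation}\label{eq:residue}
\res_{s=1}D_G(s,\phi,h)=\frac{c_S}{e}\sum_{T\ \mathrm{polar}}\vol(T)\orb(\widehat\phi\otimes P_1^h;T).
\end{equation}
On the orbit of a polar element we have, for $v\notin S$,
\begin{equation}\label{eq:P1}
P_1^{h_v}(T)=\sum_{L'}h_v(L')\,\psi(\langle X_{L'},T\rangle)\,(\chi(\varpi)q^{\kappa})^{-\lambda(A)}\,\cN(A,B_T),\qquad A=L\cap L'.
\end{equation}
In particular $P_1^h=\cN^S$ for $h=1$.
\end{theorem}
\begin{proof}
A regular semisimple element of $\mathfrak{so}_{2n}$ has kernel of dimension $0$ or $2$. Hence $\Lambda^S(s,T)$ is entire unless $T$ is polar. For polar $T$ it is $\zeta_F^S(s)$ or $\zeta_F^S(2s-1)$, with residue $c_S/e$, and $\Lambda_v(1,T)=(1-q^{-1})^{-1}$. Now apply Theorem \ref{thm:poisson}, \eqref{eq:ft} and Proposition \ref{prop:value}.
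\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
By Lemma \ref{lem:trace} and Mellin inversion, for $\sigma$ large,
\[
\sum_\n I(f^\n)w\!\left(\frac{N\n}Y\right)=\frac1{2\pi i}\int_{(\sigma)}D_G(s,\phi_s,1)\,\widetilde w(s)Y^s\,ds.
\]
The family $\phi_s$ is entire, with fixed support and fixed level. Its seminorms grow polynomially in vertical strips. By Section \ref{sec:poisson} we may move the contour to $\Re s=-C$.

If $f_S$ is simple, Theorem \ref{thm:residue} gives (1). If $V$ is anisotropic, $\Lambda^S(s,T)$ has at most simple poles, at the integers $1\leq j\leq\frac12\dim\ker T$. This gives (2) with
\begin{equation}\label{eq:Aj}
A_j(f_S)=\sum_{\dim\ker T\geq2j}\vol(T)\,\orb(\widehat{\phi_j}\otimes P^1_j;T)\res_{s=j}\Lambda^S(s,T).\qedhere
\end{equation}
\end{proof}

We call the sum in \eqref{eq:residue} the \emph{polar term}. If $h=1$ and $\widehat\phi\geq0$, all of its summands are nonnegative.

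\section{Computing the polar term}
Fix one of the spaces $W$, so that $\dim W=2\kappa$. The group $G\times H$ acts on $\VV=\Hom(V,W)$ by $(g,y)x=yxg^{-1}$. Define the adjoint $x^*$ by $(x^*w,v)_V=(w,xv)_W$. Then $\sym x{x'}=\Tr(x^*x')$ is an invariant symplectic form. The moment maps, defined by $\langle X,\mu(x)\rangle=\frac12\sym{X\cdot x}{x}$, are
\[
\mu_G(x)=x^*x\in\g,\qquad\mu_H(x)=-xx^*\in\h.
\]
The forms attached to $\mu_G(x)$ and $\mu_H(x)$ are the pullbacks by $x$ and by $x^*$ of the forms on $W$ and $V$.

Let $\VV^\rs$ be the set of surjective $x$ with $\mu_G(x)\in\g^\rs$. If $x\in\VV^\rs$ and $T=\mu_G(x)$, then $x$ induces an isometry $(V/\ker T,B_T)\cong W$. Thus $H$ acts simply transitively on the fibre of $\mu_G$ through $x$. The element $\mu_H(x)$ is invertible and regular semisimple, and it is elliptic if $T$ is.

Since $x^*$ is injective, $\mu_H$ is a submersion on $\VV^\rs$. We write $\mu_{H*}\xi$ for the density of the image of $\xi(x)\,dx$. Here $\VV$ and $\h$ carry their self-dual measures.

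\subsection{Local computation}
Let $v\notin S$, and put $\Delta_v=q^{-\dim G}\#G^0(\mathbb F_q)$.

\begin{theorem}[Fundamental lemma]\label{thm:fl}
For each spherical $h$ on $G$ there is $\xi_h\in C_c^\infty(\VV)$ such that, for $x\in\VV^\rs$ and invertible $T'\in\h^\rs$,
\[
\int_H\xi_h(yx)\,dy=P^h_1(\mu_G(x)),\qquad(\mu_{H*}\xi_h)(T')=\Delta_v\,\Lambda_v(1,T')\,P_1^{h^H}(T').
\]
The right side of the second identity refers to $(W,\chi_H)$. For $h=1$, $\xi_h$ is the characteristic function of $\LL=\Hom(L,L_W)$, where $L_W$ is the chosen lattice in $W$.
\end{theorem}
\begin{proof}
Let $\rho$ be the Heisenberg representation with $\rho(x)\rho(x')=\psi(\sym x{x'})\rho(x+x')$. Let $\omega$ be the associated Weil representation of $G\times H$, and let $\theta$ be a unit vector fixed by $\rho(\LL)$. The commutation relation of Eichler, Howe and Rallis states that
\[
\omega(h)\theta=\omega(h^H)\theta;
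\]
see \cite{Ral} and \cite[Chapitre 5]{MVW}. We put $\xi_h(x)=(\rho(x)\omega(h)\theta,\theta)$ and compute it in two ways.

Let $g\in G$, $L'=gL$, $A=L\cap L'$ and $\LL'=g\LL$. The vector $\omega(g)\theta$ is fixed by $\rho(\LL')$. Hence $(\rho(x)\omega(g)\theta,\theta)$ vanishes unless $x$ lies in the dual of $\LL\cap\LL'$, which is $\LL+\LL'=\Hom(A,L_W)$. For $x=a+a'$ with $a\in\LL$ and $a'\in\LL'$, it equals
\[
\psi(\sym{a'}a)\,(\omega(g)\theta,\theta).
\]
By \eqref{eq:X0}, $X_{L'}\cdot x\equiv a'-a$ modulo $\LL\cap\LL'$. Therefore $\psi(\sym{a'}a)=\psi(\langle X_{L'},\mu_G(x)\rangle)$.

In the Schr\"odinger model $\theta$ is the characteristic function of a lattice. The orthogonal group acts there by substitution, and the diagonal torus of the symplectic group acts by unitary dilations twisted by the discriminant character. This gives $(\omega(g)\theta,\theta)=(\chi(\varpi)q^\kappa)^{-\lambda(A)}$. Thus
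\[
\xi_h(x)=\sum_{L'}h(L')\,\psi(\langle X_{L'},\mu_G(x)\rangle)\,(\chi(\varpi)q^\kappa)^{-\lambda(A)}\,\one_{\Hom(A,L_W)}(x).
\]
The group $H$ is transitive on self-dual lattices, so the integral of $\one_{\Hom(A,L_W)}(yx)$ over $y\in H$ is $\cN(A,B_{\mu_G(x)})$. The first identity now follows from \eqref{eq:P1}.

The same computation for $\omega(h^H)\theta$ gives
\[
\xi_h(x)=\sum_{L'_W}h^H(L'_W)\,\psi(\langle X_{L_W'},\mu_H(x)\rangle)\,(\chi_H(\varpi)q^n)^{-\lambda}\,\one_{\Hom(A,L)}(x^*),
\]
where now $A=L_W\cap L_W'$ and $\lambda=\ell(L_W/A)$. For both types of $H$, the constant $\kappa$ attached to $H$ is $n-1$. Apply Lemma \ref{lem:density} with $E=L$. There $z=\chi_H(\varpi)/q$, which corresponds to $s=1$, and $\Delta(u)=\Delta_v$. The lattice $\Hom(A,L)$ has volume $q^{2n\lambda}$, and the forms integral on $A$ have volume $q^{(2n-1)\lambda}$. Hence
\[
(\mu_{H*}\xi_h)(T')=\Delta_v\sum_{L_W'}h^H(L'_W)\,\psi(\langle X_{L_W'},T'\rangle)\,(\chi_H(\varpi)q^{n-1})^{-\lambda}\,\cL(z;A,B_{T'}).
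\]
The sum is \eqref{eq:ft} for $H$ at $s=1$.
\end{proof}

\subsection{Global computation}\label{subsec:global}
We normalize $dg$ so that $\big(\prod_{v\notin S}\Delta_v\big)dg$ is the Tamagawa measure. For a full orthogonal group we use half the measure of a gauge form at each place. The measure on $H(F_S)$ is arbitrary.

\begin{definition}\label{def:match}
A family $(\phi^H)$ of simple functions \emph{matches} the simple function $\phi$ if the following holds. For each $W$ there is $\xi_S\in C_c^\infty(\VV^\rs(F_S))$, supported where $\mu_G(x)$ is elliptic at $v_0$, such that
\[
\int_{H(F_S)}\xi_S(yx)\,dy=\widehat\phi(\mu_G(x))\quad\text{for }x\in\VV^\rs(F_S),\qquad\mu_{H*}\xi_S=\widehat{\phi^H}.
\]
\end{definition}

By linearity we may take $h$ factorizable. Put $\xi=\xi_S\otimes\bigotimes_{v\notin S}\xi_{h_v}$ and
\[
\Theta_W=\int_{[G]}\int_{[H]}\sum_{x\in\VV(F)}\xi(y^{-1}xg)\,dy\,dg.
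\]

\begin{proposition}\label{prop:firstway}
Each $\Theta_W$ converges absolutely, and $\sum_W\Theta_W$ is the polar term.
\end{proposition}
\begin{proof}
Only $x\in\VV^\rs(F)$ contribute. Each fibre of $\mu_G$ is a free $H(F)$-orbit, so
\[
\Theta_W=\int_{[G]}\sum_T\int_{H(\A)}\xi(y^{-1}x_Tg)\,dy\,dg.
\]
Here $T$ runs over the polar elements with $(V/\ker T,B_T)\cong W$, and $\mu_G(x_T)=T$. By Definition \ref{def:match} and Theorem \ref{thm:fl}, the inner integral is $(\widehat\phi\otimes P_1^h)(T_g)$. With $|\xi|$ in place of $\xi$ it is bounded by lattice counts as in Lemma \ref{lem:growth}, and Lemma \ref{lem:reduction} gives convergence.

A polar $T$ that belongs to no $W$ has no self-dual lattice at some $v\notin S$. By \eqref{eq:P1} it contributes nothing to the polar term.
\end{proof}

\begin{proposition}\label{prop:secondway}
The function $D_H(s,\phi^H,h^H)$ is entire, and $\Theta_W=D_H(1,\phi^H,h^H)$.
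\end{proposition}
\begin{proof}
Let $T'\in\h(F)$ be conjugate over $F_S$ to a point where $\widehat{\phi^H}\neq0$. It is invertible. If $V$ is symplectic, then $\Lambda^S(s,T')=1$. If $V$ is quadratic, then $\Lambda^S(s,T')=L^S(s,\eta)$ with $\eta=\chi_V\chi_{T'}$. At $v_0$, this character is the discriminant character of an anisotropic plane $\ker x$, so it is nontrivial. The first assertion follows from Theorem \ref{thm:poisson} for $H$.

By the same theorem, it now suffices to show that for $y\in H(\A)$,
\begin{equation}\label{eq:fibre}
\int_{[G]}\sum_{\substack{x\in\VV(F)\\\mu_H(x)=T'}}\xi(y^{-1}xg)\,dg=\Lambda^S(1,T')\,(\widehat{\phi^H}\otimes P_1^{h^H})(T'_y).
\end{equation}
The fibre of $\mu_H$ is the variety of isometric embeddings of $(W,B_{T'})$ into $V$. If it has no rational point, then by the Hasse--Minkowski theorem it has no point at some place, and both sides vanish. Otherwise choose a rational point $x$. By Witt's theorem the fibre is $G_x\backslash G$, over $F$ and over each completion. The fibre measures defining $\mu_{H*}$ come from an invariant rational gauge form, up to constants with product $1$. We unfold as in \cite{Wei}.

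\emph{Case 1: $V$ is symplectic.} Then $G_x$ is trivial. The left side of \eqref{eq:fibre} is
\[
(\mu_{H*}\xi_S)(T_y')\prod_{v\notin S}\Delta_v^{-1}(\mu_{H*}\xi_{h_v})(T'_y).
\]

\emph{Case 2: $V$ is quadratic.} Then $G_x=\Or(\ker x)$, and $\ker x$ is an anisotropic plane with discriminant character $\eta$. On $G_x(\A)$ we use a gauge form, with the convergence factors $L_v(1,\eta)$ for $v\notin S$. The Tamagawa number of $\SO(\ker x)$ is $2$, and passing to the full orthogonal group divides the volume by $2$. Thus $[G_x]$ has volume $L^S(1,\eta)$. The left side of \eqref{eq:fibre} is
\[
L^S(1,\eta)\,(\mu_{H*}\xi_S)(T_y')\prod_{v\notin S}\Delta_v^{-1}L_v(1,\eta)^{-1}(\mu_{H*}\xi_{h_v})(T'_y).
\]

In both cases \eqref{eq:fibre} follows from Definition \ref{def:match} and Theorem \ref{thm:fl}.
\end{proof}

\subsection{The main result}
\begin{proof}[Proof of Theorem \ref{thm:compare}]
By Theorem \ref{thm:residue} and Propositions \ref{prop:firstway} and \ref{prop:secondway},
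\[
\res_{s=1}D_G(s,\phi,h)=\frac{c_S}e\sum_W\Theta_W=\frac{c_S}e\sum_WD_H(1,\phi^H,h^H).\qedhere
\]
\end{proof}

We finish with the spectral meaning of this identity. For a family $t=(t_v)_{v\notin S}$ of Satake parameters and $\Re s$ large, put
\[
D_G(s,\phi)_t=\sum_{\pi}m_\pi L^S(s,\pi\times\chi)\Tr\pi_S(f_{\phi,s}),
\]
summed over the cuspidal $\pi$ with parameters $t$.

\begin{corollary}
In the situation of Theorem \ref{thm:compare}, for every $t$,
\[
\res_{s=1}D_G(s,\phi)_t=\frac{c_S}e\sum_W\sum_{t'\mapsto t}D_H(1,\phi^H)_{t'},
\]
where $t'\mapsto t$ is the map \eqref{eq:satake}. In particular, if the left side is nonzero, then $t$ is the transfer of a cuspidal representation of one of the groups $H$.
\end{corollary}
\begin{proof}
Here we use the spectral theory of the doubling method. The kernel of $f_{\phi,s}\otimes b_s$ is the restriction to $G\times G$ of a normalized Siegel Eisenstein series \cite{GPSR}. Only the open orbit contributes, by Definition \ref{def:simple} (2). The kernel therefore continues meromorphically with uniform moderate growth \cite{Lap}. By Definition \ref{def:simple} (3) it is cuspidal in both variables, so it defines a meromorphic family of trace class operators.

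Hence $D_G(s,\phi,h)=\sum_tD_G(s,\phi)_t\,\widehat h(t)$, where $\widehat h$ is the Satake transform, and each Laurent coefficient at $s=1$ is an absolutely convergent sum. The same holds for $H$. All the parameters lie in a compact set on which the functions $\widehat h$ separate points and are stable under complex conjugation. By the Stone--Weierstrass theorem, Theorem \ref{thm:compare} holds for each $t$ separately.
\end{proof}

\appendix
\section{Simple functions and matching}\label{app}
In this appendix $\tau$ denotes an element of $F_{v_0}^\times$.

\begin{lemma}\label{lem:simple}
Let $\Phi_0\in C_c^\infty(\g(F_{v_0}))$ be supported on regular elliptic elements. If $|\tau|$ is small enough, the function $\phi_\tau$ with $\widehat{\phi_\tau}(T)=\Phi_0(\tau^2T)$ satisfies the three conditions of Definition \ref{def:simple}.
\end{lemma}
\begin{proof}
Condition (1) is clear. There are multiples $\mathfrak a\subseteq\mathfrak b$ of a maximal order in $\operatorname{End}V(F_{v_0})$, independent of $\tau$, such that $\phi_\tau$ is supported in $\tau^2\mathfrak b$ and invariant under $\g\cap\tau^2\mathfrak a$. This gives (2) for small $\tau$.

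For small $\tau$, the set $J=c(\g\cap\tau^2\mathfrak b)$ is a group. Moreover, for $X,Z\in\g\cap\tau^2\mathfrak b$,
\[
c^{-1}(c(X)c(Z))\equiv X+Z\pmod{\tau^2\mathfrak a},
\]
because the remaining terms are $O(\tau^4)$.

Let $U$ be the unipotent radical of a proper parabolic subgroup, with Lie algebra $\mathfrak u$. The integral in (3) vanishes unless $\gamma U$ meets $J$, so we may take $\gamma=c(X)\in J$. The Cayley transform carries a Haar measure on $\mathfrak u$ to one on $U$. The integral is thus $\int_{\mathfrak u}\phi_\tau(X+Z)\,dZ$. By Fourier inversion this depends only on the restriction of $\widehat{\phi_\tau}$ to $\mathfrak u^\perp$. That space is the parabolic subalgebra, which contains no regular elliptic element. So the integral is zero.
\end{proof}

\begin{proposition}\label{prop:match}
Let $\Phi_0$ be as above and let $\Phi'\in C_c^\infty(\g^\rs(F_{S-\{v_0\}}))$. If $|\tau|$ is small enough in terms of $\Phi_0$, the function $\phi$ with $\widehat\phi=\Phi_0(\tau^2\,\cdot)\otimes\Phi'$ is simple and has a matching family.
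\end{proposition}
\begin{proof}
Fix $W$ and work over a completion. The image of $\VV^\rs$ in $\g^\rs$ is open and closed if $V$ is symplectic. If $V$ is quadratic, it is the smooth hypersurface on which the Pfaffian vanishes. In both cases $\mu_G$ is a principal $H$-bundle over this image. Hence there are smooth compactly supported functions $\xi_0$ and $\xi'$ on $\VV^\rs$ whose integrals over $H$ are the restrictions of $\Phi_0$ and $\Phi'$. We may take $\xi_0$ supported above the support of $\Phi_0$.

Put $\xi_S=\xi_0(\tau\,\cdot)\otimes\xi'$, and define $\phi^H$ by $\widehat{\phi^H}=\mu_{H*}\xi_S$. This function is smooth and compactly supported because $\mu_H$ is a submersion. Its component at $v_0$ is a constant multiple of $(\mu_{H*}\xi_0)(\tau^2\,\cdot)$, and $\mu_{H*}\xi_0$ is supported on regular elliptic elements. Now apply Lemma \ref{lem:simple} to $G$ and to each of the finitely many $H$.
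\end{proof}

\begin{remark}
Suppose that $\Phi'$ is an arbitrary Schwartz function, as happens when $f_S$ is compactly supported. The polar term is an absolutely convergent sum of regular orbital integrals. A partition of unity on $\g^\rs(F_{S-\{v_0\}})$ therefore writes it as an absolutely convergent sum of polar terms covered by Proposition \ref{prop:match}. So Theorem \ref{thm:compare} also determines the limit in Theorem \ref{thm:limit} (1) for these test functions.
\end{remark}

\begin{thebibliography}{EELKW24}
\bibitem[Alt15]{Alt1} S.~A. Altu\u{g}, \emph{Beyond endoscopy via the trace formula: 1. Poisson summation and isolation of special representations}, Compos. Math. \textbf{151} (2015).
\bibitem[Alt20]{Alt3} S.~A. Altu\u{g}, \emph{Beyond endoscopy via the trace formula III: The standard representation}, J. Inst. Math. Jussieu \textbf{19} (2020).
\bibitem[Art17]{Art} J. Arthur, \emph{Problems beyond endoscopy}, in Representation theory, number theory, and invariant theory, Progr. Math. 323, 2017.
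\bibitem[Che25a]{Ch1} Y. Cheng, \emph{Beyond endoscopy for $\GL_2$ over $\QQ$ with ramification 1: Poisson summation}, arXiv:2505.18967.
\bibitem[Che25b]{Ch3} Y. Cheng, \emph{Beyond endoscopy for $\GL_2$ over $\QQ$ with ramification 3: contribution of the elliptic part}, arXiv:2508.07167.
\bibitem[Che26a]{ChS} Y. Cheng, \emph{Beyond endoscopy for the symmetric square representation: The simple trace formula case}, arXiv:2607.25383.
\bibitem[Che26b]{Ch5} Y. Cheng, \emph{Beyond endoscopy for $\GL_2$ over $\QQ$ with ramification 5: cancellation theory}, arXiv:2608.15553.
\bibitem[DE26]{DE} T. Deng and M. Espinosa, \emph{Beyond endoscopy for $\mathrm{GL}(3,\QQ)$: Isolation of the residual spectrum via Poisson summation}, arXiv:2603.21506.
\bibitem[DW26]{DW} T. Deng and D. Wu, \emph{A trace formula derivation of the functional equation for symmetric square $L$-functions}, arXiv:2606.15729.
\bibitem[EELKW24]{EELKW} M. Emory, M. Espinosa-Lara, D. Kundu and T.~A. Wong, \emph{Beyond endoscopy via Poisson summation for $\mathrm{GL}(2,K)$}, arXiv:2404.10139.
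\bibitem[FLN10]{FLN} E. Frenkel, R. Langlands and B.~C. Ng\^o, \emph{Formule des traces et fonctorialit\'e: le d\'ebut d'un programme}, Ann. Sci. Math. Qu\'ebec \textbf{34} (2010).
\bibitem[GW21]{GW} W.~T. Gan and X. Wan, \emph{Relative character identities and theta correspondence}, in Relative trace formulas, Simons Symposia, Springer, 2021.
\bibitem[GPSR87]{GPSR} S. Gelbart, I. Piatetski-Shapiro and S. Rallis, \emph{Explicit constructions of automorphic $L$-functions}, Lecture Notes in Math. 1254, 1987.
\bibitem[Her11]{He1} P.~E. Herman, \emph{Beyond endoscopy for the Rankin--Selberg $L$-function}, J. Number Theory \textbf{131} (2011).
\bibitem[Her16]{He2} P.~E. Herman, \emph{Quadratic base change and the analytic continuation of the Asai $L$-function: a new trace formula approach}, Amer. J. Math. \textbf{138} (2016).
\bibitem[JLZ24]{JLZ} D. Jiang, Z. Luo and L. Zhang, \emph{Harmonic analysis and gamma functions on symplectic groups}, Mem. Amer. Math. Soc. (2024).
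\bibitem[Kar79]{Kar} M. Karel, \emph{Functional equations of Whittaker functions on $p$-adic groups}, Amer. J. Math. \textbf{101} (1979).
\bibitem[Kit93]{Kit} Y. Kitaoka, \emph{Arithmetic of quadratic forms}, Cambridge Tracts in Math. 106, 1993.
\bibitem[KR94]{KR} S. Kudla and S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. \textbf{140} (1994).
\bibitem[Lan04]{Lan} R.~P. Langlands, \emph{Beyond endoscopy}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.
\bibitem[Lap08]{Lap} E. Lapid, \emph{A remark on Eisenstein series}, in Eisenstein series and applications, Progr. Math. 258, 2008.
\bibitem[LR05]{LR} E. Lapid and S. Rallis, \emph{On the local factors of representations of classical groups}, in Automorphic representations, $L$-functions and applications, de Gruyter, 2005.
\bibitem[MR97]{MR} Z. Mao and S. Rallis, \emph{A trace formula for dual pairs}, Duke Math. J. \textbf{87} (1997).
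\bibitem[M\oe97]{Moe} C. M\oe glin, \emph{Non nullit\'e de certains rel\`evements par s\'eries th\'eta}, J. Lie Theory \textbf{7} (1997).
\bibitem[MVW87]{MVW} C. M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, 1987.
\bibitem[Ral82]{Ral} S. Rallis, \emph{Langlands' functoriality and the Weil representation}, Amer. J. Math. \textbf{104} (1982).
\bibitem[Sar01]{Sar} P. Sarnak, \emph{Comments on Robert Langlands' lecture ``Endoscopy and Beyond''}, 2001.
\bibitem[Shi97]{Shi} G. Shimura, \emph{Euler products and Eisenstein series}, CBMS Regional Conf. Ser. in Math. 93, 1997.
\bibitem[Ven04]{Ven} A. Venkatesh, \emph{``Beyond endoscopy'' and special forms on $\mathrm{GL}(2)$}, J. Reine Angew. Math. \textbf{577} (2004).
\bibitem[War26]{War} P.~P. Warade, \emph{Jacquet--Zagier treatment of the beyond endoscopy trace formula for $\mathrm{GL}_2$}, arXiv:2609.01990.
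\bibitem[Wei65]{Wei} A. Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. \textbf{113} (1965).
\bibitem[Won26]{Won} T.~A. Wong, \emph{A primitive trace formula: General expansions}, arXiv:2612.01817.
\end{thebibliography}
\end{document}
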